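\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}[section]
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}[section]

\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand\bR{\mathbb{R}}
\newcommand\bS{\mathbb{S}}
\newcommand\bO{\mathbb{O}}
\newcommand\cF{\mathcal{F}}
\newcommand\cD{\mathcal{D}}

\begin{document}

\title[It\^o's equations with H\"older diffusion]
{On strong solvability of It\^o's equations with H\"older diffusion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Strong solutions, pathwise uniqueness, potentials of
It\^o's processes, Brownian filtrations}

\subjclass[2020]{60H10, 60J60, 60G44}

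\begin{abstract}
We find the values of $\alpha$ for which all uniformly nondegenerate
diffusion processes in $\bR^{d}$, $d\geq2$, with $\alpha$-H\"older
diffusion matrix $a$ are strong solutions of It\^o's equations. For every
$\alpha<1$ there is an $a(x)$ none of whose continuous $d\times d$ square
roots gives a strong solution. Nevertheless, if $\alpha>1/2$, every $a$ has
an explicit $d\times(d+1)$ square root for which strong existence and
pathwise uniqueness hold, even with a singular drift. For $\alpha=1/2$
we construct a process for which no number of Wiener processes
suffices. Its filtration is not Brownian, whereas the modulus of continuity
$o(r^{1/2})$ always yields a Brownian filtration.
\end{abstract}

\maketitle

\section{Introduction}

Fix an integer $d\geq2$ and $\delta\in(0,1)$, and let $\bS_{\delta}$ stand
for the symmetric $d\times d$ matrices with spectrum in
$[\delta,\delta^{-1}]$. We deal with the equation
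\begin{equation}
\label{sde}
x_{t}=x_{0}+\int_{0}^{t}\sigma(s,x_{s})\,dw_{s}
+\int_{0}^{t}b(s,x_{s})\,ds
\end{equation}
in $\bR^{d}$. Here $x_{0}$ is nonrandom, $w_{t}$ is a $d_{1}$-dimensional
Wiener process, and $\sigma$ is a $d\times d_{1}$ matrix such that
$a:=\sigma\sigma^{*}$ is $\bS_{\delta}$-valued. Any such $\sigma$ is called
a {\em root\/} of $a$.

Krylov \cite{Kr_pot} estimates the potentials of solutions of \eqref{sde}
with Borel $a$ and singular $b$ and deduces It\^o's formula for Sobolev
functions. These results concern weak solutions, whose laws depend on
$\sigma$ only through $a$. They also belong to the main tools for a
question that goes back to It\^o: can the process with given $a$ and $b$ be
built from a Wiener process in a nonanticipating way, that is, as a
{\em strong\/} solution? In this question nondegeneracy is known to
compensate for a very irregular drift (see \cite{Zv_74}, \cite{KR_05},
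\cite{RZ_21}). For $\sigma$, on the other hand, the general
multidimensional results, such as \cite{Kr_21} and \cite{XXZZ_20}, require
one derivative in the Sobolev sense.

This leaves aside the classical case of H\"older continuous $a$, in which
the law of the solution is unique. Let $\omega$ be a modulus of continuity
of $\sigma$ and let $b=0$. In dimension one the critical H\"older exponent
is $1/2$, by the theorem of Yamada and Watanabe \cite{YW_71} and the
nondegenerate examples of Barlow \cite{Ba_82}. In higher dimensions
Watanabe and Yamada \cite{WY_71} proved pathwise uniqueness when
\begin{equation}
\label{WY}
\int_{0}^{1}\frac{r\,dr}{\omega^{2}(r)}=\infty,
\end{equation}
which is only slightly weaker than the Lipschitz condition. The
counterexamples in \cite{WY_71} and \cite{Sw_01} are degenerate.

Our aim is to settle the question for all H\"older exponents. Let
$d_{1}(\alpha)$ be the least $d_{1}$ such that every $\bS_{\delta}$-valued
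$\alpha$-H\"older $a(x)$ has a continuous $d\times d_{1}$ root for which
\eqref{sde} with $b=0$ has a strong solution. By It\^o's theorem,
$d_{1}(1)=d$. We prove that
\begin{equation}
\label{answer}
\begin{gathered}
d_{1}(\alpha)=d+1\quad\text{if}\quad 1/2<\alpha<1,\\
d_{1}(\alpha)\ \text{does not exist}\quad\text{if}\quad 0<\alpha\leq1/2 .
\end{gathered}
\end{equation}
Thus the exponent $1/2$ is critical in every dimension, but to reach it one
has to choose the root properly, and the symmetric root may be a wrong
choice.

Section \ref{sec2} contains an estimate of the time which the difference of
two processes spends near the origin. This difference is degenerate, so
Aleksandrov's estimates do not give what we need. We use instead an
averaging caused by the nondegeneracy of one of the two processes.

In Section \ref{sec3} we prove the negative statements in \eqref{answer}.
Theorem \ref{thm_square} provides a scalar function $\varsigma$, close to
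$1$ and H\"older continuous with every exponent less than $1$, for which
$$
dx_{t}=\varsigma(x_{t})\,dw_{t}
$$
has no strong solution, whatever the starting point and the time interval.
No other continuous $d\times d$ root of $\varsigma^{2}\Id$ does better. If
$d\geq3$, any concave modulus violating \eqref{WY} is possible, so that
nondegeneracy does not relax \eqref{WY} at all. Theorem \ref{thm_half}
says that for the $1/2$-H\"older function
\begin{equation}
\label{half}
\varsigma(x)=1+\varepsilon\sum_{i=1}^{d}\sum_{k=0}^{\infty}
2^{-k}\sin(4^{k}x^{i})
\end{equation}
no root works, even if it is path dependent and $d_{1}=\infty$.

Section \ref{sec4} is devoted to the positive statement. In Theorem
\ref{thm_plus} the matrix $a$ may depend on $t$, and
$b\in L_{p}(\bR^{d+1})$, $p>d+2$. The root used there is {\em less\/}
regular than $\sqrt a$, and its roughness is the reason for uniqueness.

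In Section \ref{sec5} we show that, if $a$ has modulus of continuity
$o(r^{1/2})$, then the filtration of the process is generated by a
$d$-dimensional Wiener process. By \eqref{half}, $o$ cannot be replaced
with $O$.

The closest earlier work known to us is the following. Hess-Childs and
Rowan \cite{HR_26} disproved strong solvability for additive noise and time
dependent drifts of any negative H\"older regularity. Formally, Zvonkin's
transformation turns such equations into equations with a time dependent,
in general nonsymmetric, H\"older $\sigma$. Luo and Zhao \cite{LZ_26}
disproved it for a divergence-free drift in $L_{\infty}(L_{d})$. Each of
these results is about one given equation, while ours concern all roots of
a time independent $a$. For the Kraichnan model, where $d_{1}=\infty$ and
the difference of two solutions is itself a diffusion, the transition
between branching and coalescence was found in \cite{GV_00} and
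\cite{LR_02}. That picture guided our constructions. The stabilizing effect
of radial fluctuations, on which Section \ref{sec4} rests, is also pointed
out in \cite{Sw_01}. We take the comparison of two strongly correlated
copies of the noise from Tsirelson \cite{Ts_97}, who proved that Walsh's
Brownian motion has a non-Brownian filtration. Other such filtrations come
from path dependent changes of measure \cite{DFST_96} or of time
\cite{ES_99}. We know of no earlier example among uniformly nondegenerate
diffusions with continuous coefficients, and of no earlier version of
Theorems \ref{thm_plus} and \ref{thm_filtration}.

We end with notation. By $B_{R}(x)$ we mean the open ball of radius $R$
centered at $x$, $B_{R}=B_{R}(0)$, $I_{\Gamma}$ is the indicator of
$\Gamma$, and $\Id$ is the unit matrix. Matrices carry the
Hilbert--Schmidt norm. The numbers $1,1/2,1/4,\dots$ are called
{\em dyadic}. If $d\xi_{t}=e_{t}\,dt+dm_{t}$, where $m_{t}$ is a continuous
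local martingale with
$d\langle m^{i},m^{j}\rangle_{t}=c^{ij}_{t}\,dt$, we call $\xi_{t}$ an
It\^o process with drift $\cD\xi_{t}:=e_{t}$ and covariance $c_{t}$. The
completed filtration of a process $\xi$ is denoted by $\cF^{\xi}_{t}$. The
constants $N$ may change from line to line.

\section{Lacunary series and an estimate of potentials}
\label{sec2}

In this section $d=1$ is allowed. Fix $\beta\in(0,1)$ and dyadic numbers
$r_{k}$ such that
$$
r_{0}=1,\quad r_{k+1}\leq r_{k}/4,\quad k\geq0 .
$$
Put $\Lambda=4^{1-\beta}\in(1,4)$ and, for $\xi\in\bR$ and $x\in\bR^{d}$,
\begin{equation}
\label{f}
f(\xi)=\sum_{k=0}^{\infty}\Lambda^{k}r_{k}\sin(\xi/r_{k}),\quad
F(x)=f(x^{1})+\dots+f(x^{d}).
\end{equation}
These functions are bounded. The size of their increments is described by
$$
\mu(r):=\Lambda^{k}r\quad\text{for}\quad r_{k+1}<r\leq r_{k}.
$$

\begin{lemma}
\label{lem_F}
There are a constant $N$ and an integer $n\geq1$, depending only on $d$ and
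$\beta$, with the following properties.

(i) If $|x-y|\leq r\leq1$, then
$|F(x)-F(y)|\leq N\mu(r)(|x-y|/r)^{\beta}$.

(ii) If $k\geq n$, $r_{k+1}<|z|\leq r_{k}$, and $Q$ is a cube with edges of
length $2\pi r_{k-n}$ parallel to the axes, then
$$
\frac{1}{|Q|}\int_{Q}|F(x)-F(x-z)|^{2}\,dx\geq\frac{\mu^{2}(|z|)}{16}.
$$
\end{lemma}

\begin{proof}
(i) If $h=|\xi-\xi'|\in(r_{j+1},r_{j}]$, then
$$
|f(\xi)-f(\xi')|\leq h\sum_{i\leq j}\Lambda^{i}
+2\sum_{i>j}\Lambda^{i}r_{i}
\leq N\Lambda^{j}(h+r_{j+1})\leq N\mu(h).
$$
If also $h\leq r\in(r_{k+1},r_{k}]$, then $j\geq k$ and
$h\leq4^{k+1-j}r$. Hence $\Lambda^{j-k}\leq(4r/h)^{1-\beta}$ and
$\mu(h)\leq4\mu(r)(h/r)^{\beta}$. Apply this to each coordinate.

(ii) We have
$$
F(x)-F(x-z)=\sum_{i=1}^{d}\sum_{j=0}^{\infty}
2\Lambda^{j}r_{j}\sin\frac{z^{i}}{2r_{j}}\,
\cos\frac{2x^{i}-z^{i}}{2r_{j}} .
$$
The terms with $j\geq k-n$ are mutually orthogonal in $L_{2}(Q)$, because
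their periods divide the edge of $Q$. Those with $j=k$ have amplitudes at
least $\Lambda^{k}|z^{i}|/2$. So the mean square of the sum over
$j\geq k-n$ is at least $\mu^{2}(|z|)/8$. The sum of the remaining terms is
at most $\sqrt d\,\Lambda^{-n}(\Lambda-1)^{-1}\mu(|z|)$ in absolute value,
which is less than $\mu(|z|)/10$ for large $n$. Since
$8^{-1/2}-1/10>1/4$, we get (ii).
\end{proof}

From now on $n$ is the integer from Lemma \ref{lem_F}. For dyadic
$r\leq r_{n}$ find $k\geq n$ such that $r_{k+1}<r\leq r_{k}$ and set
$$
\ell(r)=2\pi r_{k-n},\quad S_{r}=\{z:r/2<|z|\leq r\},\quad
S'_{r}=\{z:r/4<|z|<2r\}.
$$
Note that $r_{k+1}<|z|\leq r_{k}$ on $S_{r}$ and that no point lies in more
than three of the sets $S'_{r}$.

\begin{example}
\label{ex_W}
If $r_{k}=4^{-k}$, then $f(\xi)=\sum_{k}4^{-\beta k}\sin(4^{k}\xi)$ is
Weierstrass's function. It is $\beta$-H\"older on $\bR$, and
$r^{\beta}/4\leq\mu(r)\leq r^{\beta}$, $\ell(r)\leq Nr$.
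\end{example}

The increment $F(x)-F(x-z)$ vanishes for many $x$. The next theorem says
that, along a nondegenerate process, it still acts as a quantity of order
$\mu(|z|)$.

\begin{theorem}
\label{thm_aver}
There is $N=N(d,\beta,\delta)$ such that the following holds. For each
dyadic $r\leq r_{n}$ there is a smooth function $W_{r}(x,z)$ on $\bR^{2d}$,
vanishing for $z\notin S'_{r}$, such that, with $\ell=\ell(r)$,
\begin{equation}
\label{Wbounds}
0\leq W_{r}\leq N\ell^{2},\quad |D_{x}W_{r}|\leq N\ell,\quad
|D_{z}W_{r}|\leq N\ell^{2}/r .
\end{equation}
If $(x_{t},z_{t})$ is an It\^o process in $\bR^{2d}$, $x_{t}$ has drift
$b_{t}$ and covariance $\varsigma_{t}^{2}\Id\in\bS_{\delta}$, and $z_{t}$
has drift $e_{t}$ and covariance $c_{t}$, then
\begin{multline}
\label{aver}
\cD W_{r}(x_{t},z_{t})\geq I_{S_{r}}(z_{t})
-NI_{S'_{r}}(z_{t})\Big[\frac{|F(x_{t})-F(x_{t}-z_{t})|^{2}}{\mu^{2}(r)}\\
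+\frac{\ell^{2}}{r^{2}}\tr c_{t}+\ell|b_{t}|
+\frac{\ell^{2}}{r}|e_{t}|\Big].
\end{multline}
If $d=1$ and $r_{k}=4^{-k}$, all second-order derivatives of $W_{r}$ are
bounded by $N$.
\end{theorem}

\begin{proof}
Fix $z_{0}\in S_{r}$. By Lemma \ref{lem_F} the function
$|F(x)-F(x-z_{0})|$ is bounded by $N\mu(r)$, and its mean square over any
cube with edges of length $\ell$ parallel to the axes is at least
$\mu^{2}(r)/64$. Therefore the open set
$$
\Gamma=\{x:|F(x)-F(x-z_{0})|>\mu(r)/10\}
$$
fills at least the fraction $2\nu$ of each such cube, where
$\nu=\nu(d,\beta)>0$. Tile $\bR^{d}$ by such cubes and take a smooth $h$,
$0\leq h\leq I_{\Gamma}$, whose mean over every tile is at least $\nu$. By
Lemma \ref{lem_F} (i) there is $\kappa=\kappa(d,\beta)\in(0,1/8)$ such that
$|F(x-z)-F(x-z_{0})|\leq\mu(r)/20$ if $|z-z_{0}|\leq2\kappa r$. For these
$z$ and all $x$,
\begin{equation}
\label{h}
h(x)\leq400\,\mu^{-2}(r)|F(x)-F(x-z)|^{2}.
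\end{equation}

Let $G$ be the kernel of $(1-\Delta)^{-1}$. It is positive, bounded away
from zero on balls, has unit integral, and $DG\in L_{1}$. Hence the
function $u(x)=\int G(y)h(x+\ell y)\,dy$ satisfies
$$
\ell^{2}\Delta u=u-h,\quad \nu_{1}\leq u\leq1,\quad |Du|\leq N/\ell,
$$
where $\nu_{1}=\nu_{1}(d,\beta)>0$. It is smooth, since $h$ is.

Take $\zeta\in C^{\infty}_{0}(B_{2\kappa r}(z_{0}))$ such that
$0\leq\zeta\leq1$, $\zeta=1$ on $B_{\kappa r}(z_{0})$, and
$r|D\zeta|+r^{2}|D^{2}\zeta|\leq N$. Its support lies in $S'_{r}$. Since
$|d\langle x^{i},z^{j}\rangle_{t}|\leq N\sqrt{\tr c_{t}}\,dt$, It\^o's
formula gives
\begin{multline*}
\cD\big[\ell^{2}u(x_{t})\zeta^{2}(z_{t})\big]\geq
\frac{\varsigma_{t}^{2}}{2}(u-h)\zeta^{2}
-N\frac{\ell}{r}\zeta\sqrt{\tr c_{t}}\\
-NI_{S'_{r}}(z_{t})\Big[\frac{\ell^{2}}{r^{2}}\tr c_{t}+\ell|b_{t}|
+\frac{\ell^{2}}{r}|e_{t}|\Big].
\end{multline*}
Here $\varsigma_{t}^{2}(u-h)\geq\delta\nu_{1}-h/\delta$ and
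$$
N\frac{\ell}{r}\zeta\sqrt{\tr c_{t}}\leq\frac{\delta\nu_{1}}{4}\zeta^{2}
+NI_{S'_{r}}(z_{t})\frac{\ell^{2}}{r^{2}}\tr c_{t}.
$$
Together with \eqref{h} this shows that
$4(\delta\nu_{1})^{-1}\ell^{2}u(x)\zeta^{2}(z)$ satisfies \eqref{aver} with
$B_{\kappa r}(z_{0})$ in place of $S_{r}$. Cover $S_{r}$ by $N(d,\beta)$
such balls and let $W_{r}$ be the sum of the corresponding functions. Then
\eqref{Wbounds} and \eqref{aver} hold. In the last assertion
$\ell\leq Nr$ and $|\ell^{2}u''|=|u-h|\leq1$, which proves it.
\end{proof}

\section{Equations without strong solutions}
\label{sec3}

\begin{definition}
Let $a(x)$ be $\bS_{\delta}$-valued, $T>0$, and let $w_{t}$ be a Wiener
process of dimension $d_{1}\leq\infty$. A {\em representation\/} of $a$ on
$[0,T]$ is a process
$$
x_{t}=x_{0}+\int_{0}^{t}\sigma_{s}\,dw_{s},\quad t\leq T,
$$
where $x_{0}$ is nonrandom, the $d\times d_{1}$ matrix $\sigma_{t}$ is
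$\cF^{w}_{t}$-predictable, and $\sigma_{t}\sigma_{t}^{*}=a(x_{t})$
$P\times dt$-a.e. It is called {\em oriented\/} if $d_{1}=d$ and
$\det\sigma_{t}$ has one and the same sign $P\times dt$-a.e.
\end{definition}

A strong solution of \eqref{sde} with $b=0$ and $\sigma\sigma^{*}=a$ is a
representation. It is oriented if $\sigma$ is a square matrix which is
continuous or positive definite.

Put $\iota=1$ if $d=2$ and $\iota=0$ if $d\geq3$.

\begin{theorem}
\label{thm_square}
Let $\omega$ be a continuous concave increasing function on $[0,\infty)$
such that $\omega(0)=0$ and
\begin{equation}
\label{conv}
\int_{0}^{1}\frac{r\ln^{\iota}(1/r)}{\omega^{2}(r)}\,dr<\infty .
\end{equation}
Then there is a function $\varsigma$ on $\bR^{d}$ such that
\begin{equation}
\label{range}
\delta^{1/2}\leq\varsigma\leq\delta^{-1/2},
\end{equation}
$|\varsigma(x)-\varsigma(y)|\leq\omega(|x-y|)$, and $a=\varsigma^{2}\Id$
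has no oriented representation for any $x_{0}$ and $T$. In particular, for
any $x_{0}$ and $T$, the equation $dx_{t}=\varsigma(x_{t})\,dw_{t}$ has no
strong solution on $[0,T]$ and pathwise uniqueness fails for it.
\end{theorem}

The last assertion follows from the first one, because weak solutions
exist, and weak existence together with pathwise uniqueness implies strong
existence \cite{YW_71}.

\begin{remark}
\label{rem_sharp}
In all dimensions one can take $\omega(r)=r\ln^{2}(1/r)$ for small $r$. If
$d\geq3$, condition \eqref{conv} is exact. Indeed, the least concave
majorant $\psi(u)$ of $\omega^{2}(\sqrt u)$ is at most
$2\omega^{2}(\sqrt u)$. If $\sigma$ has modulus $\omega$ and $b=0$, two
solutions of \eqref{sde} satisfy
$E|x_{t}-y_{t}|^{2}\leq\int_{0}^{t}\psi(E|x_{s}-y_{s}|^{2})\,ds$, and
\eqref{WY} is Osgood's condition for $\psi$. For $d=2$ the logarithm in
\eqref{conv} matches the uniqueness theorem of \cite{WY_71} for scalar
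coefficients in the plane. We do not determine the exact modulus for
nonscalar coefficients in that dimension.
\end{remark}

\begin{theorem}
\label{thm_half}
Let $F$ be taken from Example \ref{ex_W}, where either $d\geq2$ and
$\beta=1/2$, or $d=1$ and $\beta<1/2$. Let $\varsigma=1+\varepsilon F$,
with any $\varepsilon>0$ for which \eqref{range} holds. Then
$a=\varsigma^{2}\Id$ has no representation for any $d_{1}\leq\infty$,
$x_{0}$, and $T$.
\end{theorem}

Both proofs begin with the same construction. Let $d\geq1$, let $F$ be any
function of the form \eqref{f}, and let $\varsigma=1+\varepsilon F$,
$\varepsilon>0$, satisfy \eqref{range}. Suppose that $x_{t}$ is a
representation of $\varsigma^{2}\Id$ on $[0,T]$. Take an independent copy
$\tilde w$ of $w$, a number $\rho\in(0,1)$, and introduce the Wiener
process
$$
w'=\rho w+\sqrt{1-\rho^{2}}\,\tilde w .
$$
Let $(y_{t},\sigma'_{t})$ be the same functional of $w'$ as
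$(x_{t},\sigma_{t})$ is of $w$. Then $dy_{t}=\sigma'_{t}\,dw'_{t}$ and
$\sigma'_{t}(\sigma'_{t})^{*}=\varsigma^{2}(y_{t})\Id$. Relative to the
filtration of $(w,\tilde w)$, the process $z_{t}=x_{t}-y_{t}$ is a
martingale starting at zero, with bounded covariance
\begin{equation}
\label{c}
c_{t}=\big(\varsigma^{2}(x_{t})+\varsigma^{2}(y_{t})\big)\Id
-\rho\big(\sigma_{t}(\sigma'_{t})^{*}+\sigma'_{t}\sigma_{t}^{*}\big).
\end{equation}
For dyadic $r\leq r_{n}$ set
$$
g_{t}=\varsigma(x_{t})-\varsigma(y_{t}),\quad
J_{r}=E\int_{0}^{T}I_{S_{r}}(z_{t})\,dt .
$$
In the rest of the section the sums over $r$ run over dyadic numbers, and
the constants $N$ do not depend on $\rho$, $r$, $R$, or $k$.

\begin{lemma}
\label{lem_copies}
(i) We have $c_{t}\geq g_{t}^{2}\Id$. If $d\geq2$ and the representation is
oriented, the largest eigenvalue of $c_{t}$ has multiplicity at least two.

(ii) As $\rho\uparrow1$, we have $E|z_{T}|^{2}\to0$ and
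$\sum_{r\leq R}J_{r}\to T$ for each dyadic $R\leq r_{n}$.

(iii) For $r\leq r_{n}$,
\begin{equation}
\label{J}
J_{r}\leq N\ell^{2}(r)+NE\int_{0}^{T}I_{S'_{r}}(z_{t})
\Big[\frac{g_{t}^{2}}{\mu^{2}(r)}
+\frac{\ell^{2}(r)}{r^{2}}\tr c_{t}\Big]\,dt .
\end{equation}
\end{lemma}

\begin{proof}
(i) For a unit vector $\xi$ we have $|\sigma_{t}^{*}\xi|=\varsigma(x_{t})$
and $|(\sigma'_{t})^{*}\xi|=\varsigma(y_{t})$. So \eqref{c} yields
\begin{equation}
\label{clow}
(c_{t}\xi,\xi)\geq g_{t}^{2}+2(1-\rho)\varsigma(x_{t})\varsigma(y_{t}).
\end{equation}
In the oriented case
$\sigma_{t}(\sigma'_{t})^{*}=\varsigma(x_{t})\varsigma(y_{t})O$, where $O$
is orthogonal and $\det O=1$. Such an $O$ is a direct sum of plane
rotations and, if $d$ is odd, of the number $1$. Hence the smallest
eigenvalue of $O+O^{*}$ is multiple, and the assertion follows from
\eqref{c}.

(ii) If $\Pi_{j}$ is the projection on the $j$th Wiener chaos, then
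$$
E|z_{T}|^{2}=2\sum_{j\geq1}(1-\rho^{j})E|\Pi_{j}x_{T}|^{2}\to0 .
$$
By \eqref{clow} and the occupation times formula for $z^{1}_{t}$, the
process $z_{t}$ spends zero time at the origin. Therefore
$$
0\leq T-\sum_{r\leq R}J_{r}=E\int_{0}^{T}I_{|z_{t}|>R}\,dt
\leq TR^{-2}E|z_{T}|^{2}\to0 .
$$

(iii) Integrate \eqref{aver}, where now $b_{t}=e_{t}=0$ and
$F(x_{t})-F(x_{t}-z_{t})=g_{t}/\varepsilon$, take expectations, and use
\eqref{Wbounds}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_half}]
Suppose that a representation exists. For
$\phi(z)=(r^{2}+|z|^{2})^{1/2}$, Lemma \ref{lem_copies} (i) gives
$$
\tr\big(c_{t}D^{2}\phi(z)\big)
=\frac{(r^{2}+|z|^{2})\tr c_{t}-(c_{t}z,z)}{(r^{2}+|z|^{2})^{3/2}}
\geq\frac{r^{2}\tr c_{t}+(d-1)|z|^{2}g_{t}^{2}}{(r^{2}+|z|^{2})^{3/2}} .
$$
Also $\phi(z)-\phi(0)\leq|z|$. By It\^o's formula
\begin{gather}
\label{a1}
E\int_{0}^{T}I_{|z_{t}|<2r}\tr c_{t}\,dt\leq NrE|z_{T}|,\\
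\label{a2}
(d-1)E\int_{0}^{T}I_{z_{t}\ne0}\frac{g_{t}^{2}}{|z_{t}|}\,dt
\leq2E|z_{T}|,
\end{gather}
where the second estimate is obtained by letting $r\downarrow0$.

We sum \eqref{J} over $r\leq R$, recalling that $\ell(r)\leq Nr$. By
\eqref{a1} the terms with $\tr c_{t}$ contribute at most $NE|z_{T}|$. The
same is true of the terms with $g_{t}^{2}$. For $d\geq2$ this follows from
\eqref{a2}, since $\mu^{-2}(r)\leq N/|z|$ on $S'_{r}$. For $d=1$ it follows
from \eqref{a1}, since $g_{t}^{2}\leq c_{t}$ and
$\sum_{r}r^{1-2\beta}<\infty$. Thus
$$
\sum_{r\leq R}J_{r}\leq NR^{2}+NE|z_{T}| .
$$
Letting $\rho\uparrow1$ we get $T\leq NR^{2}$, which is false for small
$R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_square}]
First we choose $F$. Take $\beta=1/2$, so that $\Lambda=2$. The function
$\omega(r)/r$ is nonincreasing and, by \eqref{conv}, unbounded. For
$k\geq1$ let $\bar r_{k}$ be the largest $r\in(0,1]$ such that
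$\omega(r)\geq2^{k}r$, and let $r_{k}$ be the largest dyadic number not
exceeding $4^{-k}\bar r_{k}$. With $r_{0}=1$ we have $r_{k+1}\leq r_{k}/4$
for all $k\geq0$, and $\mu(r)\leq\omega(r)$ for $r\leq r_{1}$. By Lemma
\ref{lem_F} (i) and the boundedness of $F$, for small $\varepsilon>0$ the
function $\varsigma=1+\varepsilon F$ satisfies \eqref{range} and has
modulus $\omega$.

If $\bar r_{k}<r\leq1$, then $4^{-k}<r^{2}/\omega^{2}(r)$. Summing a
geometric series, we find
$$
\sum_{k\geq1}4^{-k}\int_{\bar r_{k}}^{1}\ln^{\iota}(1/r)\,\frac{dr}{r}
\leq\frac{4}{3}\int_{0}^{1}\frac{r\ln^{\iota}(1/r)}{\omega^{2}(r)}\,dr .
$$
It follows that the numbers $m_{k}:=\log_{2}(1/r_{k+1})$ satisfy
\begin{equation}
\label{mk}
\sum_{k}4^{-k}m_{k}^{1+\iota}<\infty,\quad\text{and hence}\quad
\sum_{k}16^{-k}m_{k}^{2}<\infty .
\end{equation}

Now suppose that an oriented representation exists. Lemma
\ref{lem_copies} (i) implies that
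$|z|^{2}\tr c_{t}-2(c_{t}z,z)\geq(d-2)|z|^{2}g_{t}^{2}$. Therefore, for
$\phi(z)=\ln(1+|z|^{2}/r^{2})$,
$$
\frac12\tr\big(c_{t}D^{2}\phi(z)\big)
=\frac{(r^{2}+|z|^{2})\tr c_{t}-2(c_{t}z,z)}{(r^{2}+|z|^{2})^{2}}
\geq\frac{r^{2}\tr c_{t}+(d-2)|z|^{2}g_{t}^{2}}{(r^{2}+|z|^{2})^{2}} .
$$
Since $E|z_{T}|^{2}\leq N$, we have $E\phi(z_{T})\leq Nm_{k}$ for
$r\geq r_{k+1}$. It\^o's formula gives
\begin{gather}
\label{b1}
E\int_{0}^{T}I_{|z_{t}|<2r}\,r^{-2}\tr c_{t}\,dt\leq Nm_{k}
\quad\text{for}\quad r\geq r_{k+1},\\
\label{b2}
(d-2)E\int_{0}^{T}I_{|z_{t}|>r_{k+1}/2}\frac{g_{t}^{2}}{|z_{t}|^{2}}\,dt
\leq Nm_{k}.
\end{gather}

Let $k\geq n$. The interval $(r_{k+1},r_{k}]$ contains at most $m_{k}$
dyadic numbers $r$, and for them $\mu(r)=2^{k}r$ and
$\ell(r)\leq N4^{-k}$. Sum \eqref{J} over these $r$. The terms with
$g_{t}^{2}$ contribute at most $N4^{-k}m_{k}^{1+\iota}$. For $d\geq3$ this
follows from \eqref{b2}, and for $d=2$ from \eqref{b1} and
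$g_{t}^{2}\leq\tr c_{t}$. By \eqref{b1} the other terms contribute at most
$N16^{-k}m_{k}^{2}$. Consequently,
$$
\sum_{r\leq r_{k}}J_{r}\leq
N\sum_{j\geq k}\big(4^{-j}m_{j}^{1+\iota}+16^{-j}m_{j}^{2}\big).
$$
The right-hand side does not depend on $\rho$ and, by \eqref{mk}, is less
than $T$ for large $k$. This contradicts Lemma \ref{lem_copies} (ii).
\end{proof}

\section{The case of $d+1$ Wiener processes}
\label{sec4}

In Theorem \ref{thm_square} every radial fluctuation of $z_{t}$ came with a
tangential one of at least the same size. One more Wiener process removes
this constraint.

\begin{assumption}
\label{ass}
The function $a(t,x)$ on $\bR^{d+1}$ is Borel and $\bS_{\delta}$-valued,
and
$$
|a(t,x)-a(t,y)|\leq K|x-y|^{\alpha}
$$
for some $K<\infty$, $\alpha\in(1/2,1]$, and all $t,x,y$. The Borel
$\bR^{d}$-valued function $b$ belongs to $L_{p}(\bR^{d+1})$ for some
$p\in(d+2,\infty]$.
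\end{assumption}

Fix $\beta\in(1/2,\alpha)$. For small $\varepsilon>0$ define a column
vector $v$ and a $d\times(d+1)$ matrix $\sigma$ by
\begin{equation}
\label{root}
\begin{gathered}
f(\xi)=\sum_{k=0}^{\infty}4^{-\beta k}\sin(4^{k}\xi),\quad
v^{i}(x)=\varepsilon f(x^{i}),\\
\sigma(t,x)=\Big(\sqrt{a(t,x)-v(x)v^{*}(x)},\ v(x)\Big).
\end{gathered}
\end{equation}
Then $\sigma\sigma^{*}=a$ and $\sigma$ is $\beta$-H\"older in $x$.

\begin{theorem}
\label{thm_plus}
There is $\varepsilon_{0}=\varepsilon_{0}(d,\delta,\beta)>0$ such that,
under Assumption \ref{ass}, for any $\varepsilon\in(0,\varepsilon_{0}]$ and
$x_{0}\in\bR^{d}$, equation \eqref{sde} with $\sigma$ from \eqref{root} has
a strong solution. Any two solutions on the same filtered probability space
with the same $x_{0}$ and $w$ coincide.
\end{theorem}

Theorems \ref{thm_square}, \ref{thm_half}, and \ref{thm_plus} together
prove \eqref{answer}.

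We need a Lyapunov function. Set
$$
\theta=3/2-\beta\in(1/2,1),\quad\gamma=\theta-2+2\beta=\beta-1/2>0 .
$$
Let $K_{0}=K_{0}(\beta)$ be the $\beta$-H\"older constant of $f$. For
$z,\xi\in\bR^{d}$ such that
\begin{equation}
\label{cone}
|\xi^{i}|\leq K_{0}|z^{i}|^{\beta},\quad i=1,\dots,d,
\end{equation}
put $H(z,\xi)=\sum_{i}|z^{i}|^{\theta-2}(\xi^{i})^{2}$, where the terms
with $z^{i}=0$ are omitted.

\begin{lemma}
\label{lem_V}
For any $\nu>0$ there is a function $V(z)\geq|z|^{\theta}$, positively
homogeneous of degree $\theta$ and smooth for $z\ne0$, such that for
$z\ne0$ condition \eqref{cone} implies
$$
\big(D^{2}V(z)\xi,\xi\big)\leq-\theta(1-\theta)H(z,\xi)+\nu|z|^{\gamma}.
$$
\end{lemma}

\begin{proof}
For $\eta\in[0,1]$ let
$$
V(z)=\sum_{i=1}^{d}Q_{i}^{\theta/2}(z),\quad
Q_{i}(z)=(z^{i})^{2}+\eta^{2}|z|^{2}.
$$
Clearly $V(z)\geq\sum_{i}|z^{i}|^{\theta}\geq|z|^{\theta}$. The
substitution $(z,\xi)\to(\lambda z,\lambda^{\beta}\xi)$ shows that we may
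assume $|z|=1$. The second derivative of $Q_{i}^{\theta/2}$ along $\xi$ is
$$
P_{i}=\theta Q_{i}^{\theta/2-1}(z)Q_{i}(\xi)
-\theta(2-\theta)Q_{i}^{\theta/2-2}(z)
\big(z^{i}\xi^{i}+\eta^{2}(z,\xi)\big)^{2}
$$
(no summation). The last square is at most $Q_{i}(z)Q_{i}(\xi)$, and
$Q_{i}(\xi)\leq NQ_{i}^{\beta}(z)$ by \eqref{cone}. Thus
$|P_{i}|\leq NQ_{i}^{\gamma/2}(z)$. Set $P_{i}=0$ where $Q_{i}(z)=0$. Since
$\gamma>0$, the function $P_{i}$ is then continuous on the compact set of
$(z,\xi,\eta)$ defined by $|z|=1$, \eqref{cone}, and $0\leq\eta\leq1$. For
$\eta=0$ we have $\sum_{i}P_{i}=-\theta(1-\theta)H$. By uniform continuity
any sufficiently small $\eta>0$ will do.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_plus}]
Let $x_{t},y_{t}$ be two solutions. Fix $T,R>0$ and let $\tau_{0}$ be the
minimum of $T$ and the first time one of the solutions is outside $B_{R}$.
We show that $x_{t}=y_{t}$ for $t\leq\tau_{0}$. For this we may assume that
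$b=0$ outside $[0,T]\times B_{R}$ and $p<\infty$.

In this proof the constants $N$ depend only on $d,\delta,\beta$. The
constants $C$ may depend on all the data, including $\varepsilon$. By
$A_{t}$ we denote various nonnegative adapted processes with
$\int_{0}^{\tau_{0}}A_{t}\,dt<\infty$ (a.s.). We take
$\varepsilon\leq1/2$ so small that $a-vv^{*}\geq(\delta/2)\Id$.

{\em Step 1: removing the drift}. This step is Zvonkin's transformation
\cite{Zv_74}, in the form used in \cite{XXZZ_20}. If $b=0$, one can skip it
and take $u=0$.

Let $Lu=(1/2)\tr(aD^{2}u)+(b,Du)$. We use the following standard fact. For
$q\in\{p/2,p\}$, all large $\lambda$, and $h\in L_{q}(\bR^{d+1})$, the
equation
\begin{equation}
\label{pde}
\partial_{t}u+Lu-\lambda u=-h
\end{equation}
has a unique solution in $W^{1,2}_{q}(\bR^{d+1})$, the same for both $q$ if
$h\in L_{p/2}\cap L_{p}$, and
$$
\|u\|_{W^{1,2}_{q}}+\lambda\|u\|_{L_{q}}\leq C\|h\|_{L_{q}}
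$$
with $C$ independent of $\lambda$. For $b=0$ this is the $L_{q}$-theory of
\cite{Kr_07}. The drift is a lower-order perturbation by the embedding
theorems, since $p>d+2$.

By Theorem 2.1 of \cite{Kr_pot},
$E\int_{0}^{\tau_{0}}|h|(t,x_{t})\,dt\leq C\|h\|_{L_{d+1}}$. Functions in
$W^{1,2}_{p}$ have bounded continuous gradients. Hence, by mollification,
It\^o's formula applies to them up to $\tau_{0}$. Use it for the solution
of \eqref{pde} with bounded compactly supported $h\geq0$. As
$W^{1,2}_{p/2}\subset L_{\infty}$, we get
\begin{equation}
\label{pot}
E\int_{0}^{\tau_{0}}h(t,x_{t})\,dt\leq C\|h\|_{L_{p/2}} .
\end{equation}
This extends to all Borel $h\geq0$ and holds for $y_{t}$ as well.

Now let the vector-valued $u\in W^{1,2}_{p}$ solve \eqref{pde} with $h=b$.
By interpolation we can fix $\lambda$ so large that
$|Du|\leq\varepsilon^{2}$. Put
$$
z_{t}=x_{t}+u(t,x_{t})-y_{t}-u(t,y_{t}).
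$$
Then $|x_{t}-y_{t}|\leq2|z_{t}|$,
$|z_{t}-(x_{t}-y_{t})|\leq2\varepsilon^{2}|z_{t}|$, and
$dz_{t}=e_{t}\,dt+\Theta_{t}\,dw_{t}$, where $|e_{t}|\leq C|z_{t}|$ and
$$
\Theta_{t}=\big[(\Id+Du)\sigma\big](t,x_{t})
-\big[(\Id+Du)\sigma\big](t,y_{t}).
$$
Let $M\in L_{p}$ be the maximal function of $|D^{2}u|$ in the variable $x$.
For almost all $t$ and all $x,y$,
$$
|Du(t,x)-Du(t,y)|\leq N|x-y|\big(M(t,x)+M(t,y)\big).
$$
So \eqref{pot} with $h=M^{2}$ yields
$|Du(t,x_{t})-Du(t,y_{t})|^{2}\leq A_{t}|z_{t}|^{2}$.

{\em Step 2: the main part of $\Theta_{t}$}. Set
$\xi^{i}_{t}=f(x^{i}_{t})-f(x^{i}_{t}-z^{i}_{t})$. The pair
$(z_{t},\xi_{t})$ satisfies \eqref{cone}. Since $2\beta>1$,
$$
|v(x_{t})-v(y_{t})-\varepsilon\xi_{t}|
\leq N\varepsilon|z_{t}-(x_{t}-y_{t})|^{\beta}
\leq N\varepsilon^{2}|z_{t}|^{\beta}.
$$
The square root is Lipschitz on the matrices $\geq(\delta/2)\Id$. Hence the
increment of $\sqrt{a-vv^{*}}$ between $x_{t}$ and $y_{t}$ is at most
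$$
N\varepsilon^{2}|z_{t}|^{\beta}+NK|z_{t}|^{\alpha}
\leq N\varepsilon^{2}|z_{t}|^{\beta}+C|z_{t}|,
$$
where we used Young's inequality and $\beta<\alpha\leq1$. Let
$\Theta^{0}_{t}$ be the $d\times(d+1)$ matrix whose last column is
$\varepsilon\xi_{t}$ and whose other columns vanish. The above estimates
and Step 1 give
\begin{equation}
\label{Theta}
\begin{gathered}
|\Theta_{t}-\Theta_{t}^{0}|^{2}\leq
N\varepsilon^{4}|z_{t}|^{2\beta}+A_{t}|z_{t}|^{2},\\
|\Theta^{0}_{t}|^{2}\leq N\varepsilon^{2}|z_{t}|^{2\beta},\quad
|\Theta_{t}|^{2}\leq N|z_{t}|^{2\beta}+A_{t}|z_{t}|^{2}.
\end{gathered}
\end{equation}
It follows that
\begin{equation}
\label{cov}
|\Theta_{t}\Theta_{t}^{*}-\varepsilon^{2}\xi_{t}\xi_{t}^{*}|
\leq\varepsilon|\Theta_{t}^{0}|^{2}
+\frac{2}{\varepsilon}|\Theta_{t}-\Theta_{t}^{0}|^{2}
\leq N\varepsilon^{3}|z_{t}|^{2\beta}+A_{t}|z_{t}|^{2}.
\end{equation}

{\em Step 3: averaging}. Take $n$ and $W_{r}$ from Section \ref{sec2} in
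dimension one with $r_{k}=4^{-k}$, and set
$$
W(x,z)=\sum_{i=1}^{d}\sum_{r\leq r_{n}}r^{\gamma}W_{r}(x^{i},z^{i}),
$$
where $r$ runs over dyadic numbers. Since $\gamma>0$, Theorem
\ref{thm_aver} shows that the series converges in $C^{2}$ and
\begin{equation}
\label{W}
0\leq W\leq N|z|^{2+\gamma},\quad
|D_{x}W|+|D_{z}W|\leq N|z|^{1+\gamma}.
\end{equation}

Let $\tau$ be the minimum of $\tau_{0}$ and the first time
$|z_{t}|=r_{n}$. Below $t<\tau$, so that $|z_{t}|\leq r_{n}\leq1$. Each
pair $(x^{i}_{t},z^{i}_{t})$ satisfies the assumptions of Theorem
\ref{thm_aver}, because $\delta\leq a^{ii}\leq\delta^{-1}$. On $S'_{r}$ the
numbers $r$ and $|z^{i}|$ are comparable, and therefore
$r^{\gamma}\mu^{-2}(r)\leq N|z^{i}|^{\theta-2}$. Also
$\sum_{i}|z^{i}|^{\gamma}\geq|z|^{\gamma}$. Writing
$H_{t}=H(z_{t},\xi_{t})$, we obtain from \eqref{aver}
\begin{equation}
\label{DW}
\begin{aligned}
\cD W(x_{t},z_{t})&\geq|z_{t}|^{\gamma}-N_{1}H_{t}
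-N\big(|\Theta_{t}|^{2}+|z_{t}|\,|b(t,x_{t})|+|z_{t}|\,|e_{t}|\big)\\
&\geq|z_{t}|^{\gamma}-N_{1}H_{t}-A_{t}|z_{t}|^{\theta},
\end{aligned}
\end{equation}
where $N_{1}=N_{1}(d,\delta,\beta)$. In the last step we used
\eqref{Theta} and $\theta<1<2\beta$.

Set $\nu=\theta(1-\theta)/(2N_{1})$ and take $V$ from Lemma \ref{lem_V}.
Note that $V$ depends only on $d,\delta,\beta$. Introduce
$$
U_{t}=V(z_{t})-\nu\varepsilon^{2}W(x_{t},z_{t}).
$$
By \eqref{W}, for small $\varepsilon$ we have
$|z_{t}|^{\theta}/2\leq U_{t}\leq N|z_{t}|^{\theta}$. On the set
$\{z_{t}\ne0\}$ we understand the drifts and covariances of $V(z_{t})$ and
$U_{t}$ as the expressions given by It\^o's formula. There, by \eqref{cov}
and Lemma \ref{lem_V},
$$
\cD V(z_{t})\leq-\nu\varepsilon^{2}N_{1}H_{t}
+\frac{\nu\varepsilon^{2}}{2}|z_{t}|^{\gamma}
+N\varepsilon^{3}|z_{t}|^{\gamma}+A_{t}|z_{t}|^{\theta}.
$$
When we subtract \eqref{DW} multiplied by $\nu\varepsilon^{2}$, the terms
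with $H_{t}$ cancel. Thus
\begin{equation}
\label{DU}
\cD U_{t}\leq\varepsilon^{2}(N\varepsilon-\nu/2)|z_{t}|^{\gamma}
+A_{t}|z_{t}|^{\theta}\leq A_{t}U_{t},
\end{equation}
provided that $\varepsilon\leq\varepsilon_{0}(d,\delta,\beta)$.
Furthermore, by \eqref{Theta} and \eqref{W} the covariance of $U_{t}$ is at
most
\begin{equation}
\label{covU}
N|z_{t}|^{2\theta-2}|\Theta_{t}|^{2}+N|z_{t}|^{2+2\gamma}
\leq NU_{t}^{1+\gamma/\theta}+A_{t}U_{t}^{2}.
\end{equation}

{\em Step 4: the origin}. Take a smooth convex $\psi$ on $\bR$ such that
$\psi=0$ on $(-\infty,1]$ and $\psi'=1$ on $[2,\infty)$. For $\kappa>0$ let
$U^{\kappa}_{t}=\kappa\psi(U_{t}/\kappa)$. This is a $C^{2}$ function of
$(x_{t},z_{t})$, since it vanishes for small $|z_{t}|$. Also
$U_{0}^{\kappa}=0$ and $U^{\kappa}_{t}\geq(U_{t}-2\kappa)_{+}$. As $\psi''$
vanishes outside $[1,2]$, It\^o's formula, \eqref{DU}, and \eqref{covU}
give
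$$
\cD U^{\kappa}_{t}\leq N\kappa^{\gamma/\theta}+A_{t}U_{t}
\leq N\kappa^{\gamma/\theta}+A_{t}U^{\kappa}_{t}+2\kappa A_{t},
$$
with $A_{t}$ independent of $\kappa$. Fix this $A_{t}$ and let
$\Phi_{t}=\exp(-\int_{0}^{t}A_{s}\,ds)$. Then $\Phi_{\tau}>0$ and
$\int_{0}^{\tau}A_{t}\Phi_{t}\,dt\leq1$. By localization and Fatou's lemma,
$$
E\Phi_{t\wedge\tau}(U_{t\wedge\tau}-2\kappa)_{+}
\leq NT\kappa^{\gamma/\theta}+2\kappa .
$$
Letting $\kappa\downarrow0$ we conclude that $z_{t\wedge\tau}=0$ (a.s.) for
all $t$. Hence $\tau=\tau_{0}$ and $x_{t}=y_{t}$ for $t\leq\tau_{0}$. Since
$T$ and $R$ are arbitrary, pathwise uniqueness follows.

It remains to prove existence. For $b=0$ a weak solution exists by
Skorokhod's theorem, because $\sigma$ is bounded and continuous in $x$. The
drift is then added by Girsanov's theorem with the integrand
$\sigma^{*}a^{-1}b$. For $p=\infty$ Novikov's condition is obvious. For
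$p<\infty$ it follows, by Khasminskii's lemma, from the conditional version
of \eqref{pot} for the driftless solution, for which no stopping at
$\partial B_{R}$ is needed. By the Yamada--Watanabe theorem the solution is
strong.
\end{proof}

\section{Application to filtrations}
\label{sec5}

Let $a(x)$ be continuous and $\bS_{\delta}$-valued, let $\sigma=\sqrt a$,
and let $x_{t}$ be a weak solution of \eqref{sde} with $b=0$. The
filtration $\cF^{x}_{t}$ is called {\em Brownian\/} if
$\cF^{x}_{t}=\cF^{\hat w}_{t}$ for some Wiener process $\hat w$ and all
$t$. In that case, by the martingale representation theorem, $x_{t}$ is a
representation of $a$. So Theorem \ref{thm_half} shows that the filtration
is not Brownian for the $1/2$-H\"older coefficient \eqref{half}. The
following theorem shows that no better modulus is possible in such an
example.

\begin{theorem}
\label{thm_filtration}
Suppose that
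$$
\omega(r):=\sup_{|x-y|\leq r}|\sigma(x)-\sigma(y)|=o(r^{1/2})
\quad\text{as}\quad r\downarrow0 .
$$
Then $\cF^{x}_{t}$ is generated by a $d$-dimensional Wiener process.
\end{theorem}

The proof combines the reflection coupling of Lindvall and Rogers
\cite{LR_86} with a category argument. Arguments of the latter kind are
known in the isomorphism theory of dynamical systems (see \cite{BKS_00}).

The process $w_{t}=\int_{0}^{t}\sigma^{-1}(x_{s})\,dx_{s}$ is an
$\cF^{x}_{t}$-Wiener process. Let $\bO$ be the set of
$\cF^{x}_{t}$-predictable processes $O_{t}$ with values in the orthogonal
$d\times d$ matrices. It is a complete metric space with the distance
$$
\Big(E\int_{0}^{\infty}e^{-t}|O_{t}-O'_{t}|^{2}\,dt\Big)^{1/2}.
$$
Every $O\in\bO$ defines a Wiener process
$w^{O}_{t}=\int_{0}^{t}O_{s}\,dw_{s}$.

\begin{lemma}
\label{lem_approx}
There are $O^{j}\in\bO$ converging to $\Id$ such that, with
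$w^{j}=w^{O^{j}}$, for any $t$ and any square integrable
$\cF^{x}_{t}$-measurable $\xi$,
\begin{equation}
\label{approx}
E(\xi\mid\cF^{w^{j}}_{t})\to\xi\quad\text{in}\quad L_{2}
\quad\text{as}\quad j\to\infty .
\end{equation}
\end{lemma}

\begin{proof}
Take $K>0$ and $R\in(0,1]$ such that $\omega^{2}(r)\leq Kr$ for all $r$ and
$\omega(R)\leq\sqrt\delta$. Fix $r\in(0,R/2]$. For $x,y\in\bR^{d}$ and
$z=x-y$ set $O(x,y)=\Id$ if $|z|\leq r$, and otherwise
$$
O(x,y)=\Id-2ee^{*},\quad e=\sigma^{-1}(y)z/|\sigma^{-1}(y)z| .
$$
Let $\Theta(x,y)=\sigma(x)-\sigma(y)O(x,y)$. For $|z|>r$,
$$
\Theta=\sigma(x)-\sigma(y)+2|\sigma^{-1}(y)z|^{-1}ze^{*}.
$$
Hence, with $\hat z=z/|z|$,
\begin{equation}
\label{refl}
|\hat z^{*}\Theta|\geq2\sqrt\delta-\omega(|z|),\quad
|(\Id-\hat z\hat z^{*})\Theta|^{2}\leq K|z| .
\end{equation}

Take a smooth nondecreasing $\chi$ such that $\chi=0$ on $[0,1/2]$ and
$\chi=1$ on $[1,\infty)$, and set
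$$
\phi(z)=\int_{0}^{|z|}\chi(u/r)e^{-Ku/\delta}\,du .
$$
This function is bounded along with all its derivatives. We claim that
\begin{equation}
\label{gen}
\tr\big(\Theta\Theta^{*}D^{2}\phi(z)\big)\leq N\omega^{2}(r)/r+N\phi(z),
\end{equation}
where $N$ does not depend on $r$. For $|z|\leq r$ this holds because
$|\Theta|\leq\omega(r)$ and $|D^{2}\phi|\leq N/r$. For $|z|>r$ the
left-hand side equals
$$
e^{-K|z|/\delta}\Big(|z|^{-1}|(\Id-\hat z\hat z^{*})\Theta|^{2}
-\frac{K}{\delta}|\hat z^{*}\Theta|^{2}\Big).
$$
By \eqref{refl} this is nonpositive if $|z|\leq R$, and it is at most
$K\leq N\phi(z)$ if $|z|>R$.

For $h>0$ let $t'$ denote the largest multiple of $h$ that is less than
$t$. Define recursively
$$
y_{0}=x_{0},\quad O_{t}=O(x_{t'},y_{t'}),\quad
dy_{t}=\sigma(y_{t'})O_{t}\,dw_{t}.
$$
Then $O\in\bO$. Moreover, $y_{t}$ is $\cF^{w^{O}}_{t}$-measurable, being
the Euler scheme driven by $w^{O}$. For $z_{t}=x_{t}-y_{t}$ we have
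$$
dz_{t}=\big[\Theta(x_{t'},y_{t'})+\sigma(x_{t})-\sigma(x_{t'})\big]\,dw_{t}.
$$
The functions $\sigma,\phi,D^{2}\phi$ are bounded and uniformly continuous,
and $E|x_{t}-x_{t'}|^{2}+E|z_{t}-z_{t'}|^{2}\leq Nh$. Therefore It\^o's
formula and \eqref{gen}, used at $(x_{t'},y_{t'})$, give
$$
E\phi(z_{t})\leq t\big(N\omega^{2}(r)/r+\eta(r,h)\big)
+N\int_{0}^{t}E\phi(z_{s})\,ds,
$$
where $\eta(r,h)\to0$ as $h\downarrow0$ for fixed $r$.

Choose a sequence of pairs $(r,h)$ along which $r$, $h$, and $\eta(r,h)$
tend to zero, and let $O^{j},y^{j},z^{j}$ be the corresponding processes.
Since $\phi(z)\geq\int_{r}^{|z|}e^{-Ku/\delta}\,du$, Gronwall's inequality
shows that $z^{j}_{t}\to0$ in probability for each $t$. The fourth moments
of $z^{j}_{t}$ are bounded, so
$$
E\int_{0}^{t}|\sigma(x_{s})-\sigma(y^{j}_{s'})O^{j}_{s}|^{2}\,ds
=E|z^{j}_{t}|^{2}\to0 .
$$
As $\sigma(y^{j}_{s'})\to\sigma(x_{s})$ in probability and $\sigma^{-1}$ is
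bounded, we get $O^{j}\to\Id$. Finally, $y^{j}_{s}\to x_{s}$ implies
\eqref{approx} when $\xi$ is a bounded continuous function of finitely many
$x_{s}$, $s\leq t$. Such $\xi$ are dense, and conditional expectations are
contractions in $L_{2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_filtration}]
For rational $t,\varepsilon>0$ let $G(t,\varepsilon)$ be the set of
$O\in\bO$ such that $E|x_{t}-\Psi(w^{O})|<\varepsilon$ for some bounded
continuous $\bR^{d}$-valued function $\Psi$ on $C([0,t],\bR^{d})$. This set
is open, by Doob's inequality. If $O$ belongs to all the sets
$G(t,\varepsilon)$, then $x_{t}$ is $\cF^{w^{O}}_{t}$-adapted, and hence
$\cF^{x}_{t}=\cF^{w^{O}}_{t}$. By Baire's theorem it suffices to prove that
each $G(t,\varepsilon)$ is dense.

Let $\pi$ be a Borel map sending each $d\times d$ matrix to a nearest
orthogonal one. Then $|\pi(M)-O|\leq2|M-O|$ for any matrix $M$ and any
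orthogonal $O$. Applying $\pi$ to simple processes, we see that $\bO$ has a
dense subset consisting of the processes
$$
H_{s}=\sum_{k=0}^{m}\xi_{k}I_{(t_{k},t_{k+1}]}(s),\quad
0=t_{0}<\dots<t_{m}<t_{m+1}=\infty,
$$
with orthogonal $\cF^{x}_{t_{k}}$-measurable $\xi_{k}$. Fix such an $H$.
With $O^{j}$ and $w^{j}$ from Lemma \ref{lem_approx}, let $H^{j}$ be
obtained from $H$ by replacing $\xi_{k}$ with
$$
\xi^{j}_{k}=\pi\big(E(\xi_{k}\mid\cF^{w^{j}}_{t_{k}})\big).
$$
By the lemma, $H^{j}O^{j}\to H$ in $\bO$. The Wiener process defined by
$H^{j}O^{j}$ is $\hat w^{j}_{s}=\int_{0}^{s}H^{j}_{u}\,dw^{j}_{u}$, and
$$
w^{j}_{s}-w^{j}_{t_{k}}
=(\xi^{j}_{k})^{*}(\hat w^{j}_{s}-\hat w^{j}_{t_{k}}),
\quad t_{k}<s\leq t_{k+1}.
$$
Induction on $k$ shows that $\hat w^{j}$ and $w^{j}$ generate the same
filtration. So \eqref{approx} with $\xi=x_{t}$ implies that
$H^{j}O^{j}\in G(t,\varepsilon)$ for all large $j$, and the density
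follows.
\end{proof}

\begin{remark}
Take $\varsigma$ from Theorem \ref{thm_square} with $\omega(r)=r^{3/4}$. By
Theorem \ref{thm_filtration} the matrix $\varsigma^{2}\Id$ has a
representation with $d_{1}=d$, though it has no oriented one. So the sign
condition in Theorem \ref{thm_square} cannot be dropped. The root produced
by Theorem \ref{thm_filtration} may depend on the whole past. We do not
know whether a Borel $d\times d$ root $\sigma(x)$ with determinant of
variable sign can serve instead.
\end{remark}

\end{document}
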